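\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,times}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\NN}{\mathcal N}
\newcommand{\bL}{\mathbf L}
\newcommand{\by}{\mathbf y}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Gravitational Collapse for Polytropic Gaseous Stars:\\ Nonlinear Stability of the Yahil Solution}
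\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Yahil's self-similar collapsing solution of the gravitational Euler-Poisson system is nonlinearly asymptotically stable under radial perturbations, for every polytropic index $\ga\in[\frac65,\frac54]$. Consequently, an open set of smooth radial stars of finite mass and energy collapses at the centre, with the Yahil profile and before any shock forms. The main step is mode stability. We transform the linearised flow into a damped wave equation and obtain the sign of the damping from invariant regions of the profile equations. The proof uses no computer assistance.
\end{abstract}

\tableofcontents

\section{Introduction and the main result}

A self-similar solution can describe the collapse of an actual star only if it attracts nearby solutions. For polytropic gases, the standard model of the collapsing core is the solution found numerically by Yahil~\cite{Yahil83} and constructed rigorously by Guo, Had\v zi\'c, Jang and Schrecker~\cite{GHJS22}. We show that it is an attractor of the radial dynamics for an explicit interval of indices.

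The density $\varrho(t,r)$ and the radial velocity $u(t,r)$ of a spherical self-gravitating gas with pressure $\varrho^\ga$ solve
\begin{equation}\label{E:EP}
\pa_t\varrho+\frac1{r^2}\pa_r(r^2\varrho u)=0,\qquad
\pa_tu+u\pa_ru+\frac{\pa_r\varrho^\ga}{\varrho}+\frac m{r^2}=0,\qquad
m=4\pi\int_0^r\varrho\,\tilde r^2\dif\tilde r .
\end{equation}
A constant in front of the pressure can be scaled away. The sound speed is $c=(\ga\varrho^{\ga-1})^{1/2}$. Throughout,
\[
\de=\ga-1,\qquad b=2-\ga,\qquad \eps=4-3\ga .
\]
For $1<\ga<\frac43$, the scale invariant solutions that collapse at time $T$ have the form
\begin{equation}\label{E:SS}
\varrho_T(t,r)=\frac{\rho(y)}{(T-t)^2},\qquad u_T(t,r)=\frac{r\,(\om(y)-b)}{T-t},\qquad y=\frac r{(T-t)^b},
\end{equation}
where, with $F=2\om^2+\de\om+\de b$,
\begin{equation}\label{E:ODE}
\big(\ga\rho^\de-y^2\om^2\big)\rho_y=y\rho\Big(F-\frac{4\pi\rho\om}{\eps}\Big),\qquad (y^3\rho\om)_y=\eps y^2\rho .
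\end{equation}

\begin{definition}[Yahil profile]\label{D:YAHIL}
A Yahil profile is a solution of \eqref{E:ODE}, real-analytic on $(0,\infty)$ and $C^1$ on $[0,\infty)$, with the following properties.
\begin{itemize}
\item[(i)] $\rho(0)>\frac1{6\pi}$, $\om(0)=\frac\eps3$, and $\rho>0$, $\rho_y<0$, $\om_y>0$ on $(0,\infty)$.
\item[(ii)] There is a sonic point $y_*$ such that $\ga\rho^\de-y^2\om^2$ is positive for $y<y_*$ and negative for $y>y_*$.
\item[(iii)] $y^{1/b}(b-\om)\to k_1>0$ and $y^{2/b}\rho\to k_2>0$ as $y\to\infty$.
\end{itemize}
\end{definition}

Such a profile exists for every $\ga\in(1,\frac43)$ by \cite[Theorem 1.3, Lemma 3.9 and Section 4.4]{GHJS22}. We use no other information about it. The solution \eqref{E:SS} has finite energy exactly when $\ga>\frac65$, which is the regime Yahil singled out as physical.

We identify $u$ with a radial vector field on $\R^3$, and write $B_Y\subset\R^3$ for the ball of radius $Y$ about the origin. The envelope of the star will be measured by the inverse of its local dynamical time,
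\[
\NN[\varrho,u]=|\pa_ru|+|\pa_rc|+\frac{|u|+c}{r}+\varrho^{1/2}+\Big(\frac m{r^3}\Big)^{1/2}.
\]

\begin{theorem}\label{T:MAIN}
Let $\ga\in[\frac65,\frac54]$, let $(\rho,\om)$ be a Yahil profile, and let $Y>y_*$. There are $k\in\mathbb N$ and $\sigma,\alpha_0,C>0$ such that the following holds. Let $(\varrho_{\rm in},u_{\rm in})$ be smooth radial data on $\R^3$ at $t=0$, with $\varrho_{\rm in}>0$ and
\begin{equation}\label{E:CLOSE}
\big\|(\varrho_{\rm in},u_{\rm in})-(\varrho_1,u_1)(0,\cdot)\big\|_{H^k(B_{2Y})}\le\alpha,\qquad 0<\alpha\le\alpha_0 .
\end{equation}
\begin{itemize}
\item[(i)] There is $T$ with $|T-1|\le C\alpha$ such that the solution of \eqref{E:EP} exists and is smooth in $\mathcal C=\{0\le t<T,\ r\le Y(T-t)^b\}$, and
\begin{equation}\label{E:DECAY}
\Big\|\Big((T-t)^2(\varrho-\varrho_T),\ (T-t)^\de(u-u_T)\Big)\big(t,(T-t)^b\,\cdot\,\big)\Big\|_{H^k(B_Y)}\le C\alpha\,(T-t)^\sigma .
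\end{equation}
\item[(ii)] There are $n_0,Y_0>0$, depending only on the profile, with the following property. If in addition $Y\ge Y_0$ and
\begin{equation}\label{E:ENVELOPE}
\NN[\varrho_{\rm in},u_{\rm in}]\le n_0\quad\text{for }r\ge2Y,
\end{equation}
then the solution is smooth on $([0,T]\times\R^3)\setminus\{(T,0)\}$, and as $r\to0$
\begin{equation}\label{E:FINAL}
\varrho(T,r)=r^{-2/b}\big(k_2+O(r^{\sigma/b})\big),\qquad u(T,r)=-r^{-\de/b}\big(k_1+O(r^{\sigma/b})\big).
\end{equation}
\end{itemize}
\end{theorem}

Condition \eqref{E:ENVELOPE} does not ask the envelope to be close to the Yahil solution. In Section~\ref{S:PROOF} we exhibit data of finite mass and energy for which \eqref{E:CLOSE} and \eqref{E:ENVELOPE} hold with room to spare. Self-similar collapse therefore occurs for an open set of such radial stars. The rate of collapse, the core profile and the constants in \eqref{E:FINAL} are the same for all of them.

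The closest earlier result is the nonlinear radial stability of the isothermal ($\ga=1$) Larson-Penston solution \cite{Larson69,Penston69,GHJ21b}, proved by Guo, Had\v zi\'c, Jang and Schrecker~\cite{GHJS25}. They exclude growing modes by energy estimates at low and high frequencies, and by rigorous numerical integration of the eigenvalue equation in between. All three regimes use interval arithmetic. To our knowledge, stability of the Yahil solution had not been proved for any $\ga>1$, even at the level of modes. For numerical studies of the modes of these solutions see \cite{HN97,HM00,Lai00}.

Other collapsing solutions include the Goldreich-Weber stars at $\ga=\frac43$ \cite{GW80}, the white dwarfs modelled on them \cite{CL26}, the dust-like solutions of \cite{GHJ21a}, and the Hunter-type profiles for $\ga<\frac65$ \cite{Sandine23,Sandine25}. None of these constructions gives an open set of collapsing data. Without gravity, the isentropic implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS22} are stable up to finite codimension, and Cicortas, Rodnianski and Sandine \cite{CRS26} showed that they are unstable to shock formation. Chen, Shkoller and Vicol \cite{CSV26} found radially stable non-isentropic implosions within a class where the pressure vanishes at the origin.

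\begin{remark}[The range of $\ga$]
Theorem~\ref{T:MAIN} does not cover $1<\ga<\frac65$ or $\frac54<\ga<\frac43$. In particular it omits the value $\ga=1.3$ often used for supernova cores \cite{Lai00}. The bound $\ga\le\frac54$ is used only to prove Proposition~\ref{P:KEY}, a set of pointwise inequalities for the profile in which no spectral parameter appears. The theorem holds for any $\ga\in[\frac65,\frac43)$ for which those inequalities are true. We make no claim about non-radial perturbations.
\end{remark}

\subsection{Methodology}

The profile is not explicit, no small parameter is available, and the linearised operator is not self-adjoint. Inside the backward sonic cone $\{y<y_*\}$ one can pass to static coordinates $(\tau,X)$, as Bizo\'n \cite{Bizon00} did for wave maps. This makes the eigenvalue problem self-adjoint, but only for growth rates with $\re\la>a$, where
\[
a=\frac{7-5\ga}2 .
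\]
The difficulty is the strip $0\le\re\la\le a$. The proof has four steps.

\textbf{Step 1: a damped wave equation.} We divide the Lagrangian displacement by the background velocity, which is the time translation mode, and differentiate along the outgoing characteristics. The resulting quantity $A$ vanishes for the time translation mode and solves
\[
(\pa_\tau+5\de)(\pa_\tau+W)A=\varpi^{-1}\pa_X(\varpi\,\pa_XA).
\]
Here $\varpi$ is a weight, $W=-\pa_X\log q$, and $q$ is the coefficient with which outgoing sound waves are reflected into incoming ones. Removing a symmetry mode by factorisation is the supersymmetric method of \cite{CDGH16,CDG17}. Differentiating along one characteristic is the classical Laplace transformation \cite{Darboux}. Combining them produces the damping term $W$.

\textbf{Step 2: the sign of the damping.} We prove that $q>0$ and $W>2a$. Invariant regions alone give the necessary control of the profile. One of them is propagated outwards from the origin, and another inwards from the sonic point. We never need to locate $y_*$ or $\rho(0)$.

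\textbf{Step 3: mode stability.} When $\om$ is used as the independent variable, the profile equations form a cooperative system. This yields a positive solution of the equation for $A$ at $\la=0$. A single integration by parts then excludes all nontrivial modes with $\re\la\ge0$, real or complex.

\textbf{Step 4: the nonlinear problem.} Here we follow the scheme of \cite{MRRS22,GHJS25}. Dissipativity of high derivatives gives decay of the semigroup. A top order energy estimate repairs the loss of derivatives, and the collapse time is chosen by a topological argument. We commute with powers of the Laplacian weighted by the sound speed, so that dissipativity follows directly from $\rho_y<0<\om_y$.

Section~\ref{S:PROFILE} contains Step 2, Section~\ref{S:MODE} contains Steps 1 and 3, and Section~\ref{S:NONLINEAR} contains Step 4. The exterior region is treated in Section~\ref{S:PROOF}. Two algebraic lemmas are proved in Appendix~\ref{A:ALG}. All decimals in the paper denote exact rational numbers.

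\section{The profile inside the sonic cone}\label{S:PROFILE}

From now on $\frac15\le\de\le\frac14$. We set
\[
g=\frac{2+\de}4,\qquad \mu=\frac{5\de}2,\qquad\text{so that }a=1-\mu .
\]

\subsection{Scale invariant variables}

Let $x=\log y$ and $x_*=\log y_*$. A prime denotes $\frac{\mathrm d}{\mathrm dx}$. Define
\begin{gather*}
U=b-\om,\qquad w=3-\frac\eps\om,\qquad S=\frac{\sqrt{\ga\rho^\de}}y,\qquad G=S^2-\om^2,\qquad D=\frac{4\pi\rho\om}\eps,\\
R=-\frac{\rho'}\rho,\qquad N=\frac{\om'}U,\qquad j=\frac{\om'}{\om w},\qquad z=\om R,\qquad \ka=\om+\om'+\frac{\de z}2,\qquad h=\frac{RG}\om .
\end{gather*}
The enclosed mass of the profile is $y^3D$. By Definition~\ref{D:YAHIL},
\[
0<U<\tfrac23,\qquad 0<w<\tfrac2b,\qquad R,N,j>0,\qquad \ka\ge\tfrac\eps3 .
\]
Moreover $G,h>0$ for $x<x_*$, and both vanish at $x_*$. We write $\ka_*=\ka(x_*)$. System \eqref{E:ODE} gives
\begin{equation}\label{E:BASIC}
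RG=D-F,\qquad \om'=\om(R-w),\qquad D'=-wD,\qquad G'=-(2+\de R)G-2\om\ka .
\end{equation}
Since $2-bw=\eps U/\om$, we also have
\begin{equation}\label{E:RN}
R=w(1+j)=w+\frac{N(2-bw)}\eps,\qquad 2+\de R-w=\frac{U(\eps+\de N)}\om .
\end{equation}
In particular $R,j,z,\ka$ are explicit functions of $(\om,N)$.

\begin{lemma}\label{L:ENDS}
Near $y=0$, $\rho$ and $\om$ are smooth functions of $y^2$. Each of $R,w,N$ is $y^2$ times a positive smooth function, and $j\to\frac23$ as $y\to0$. For large $y$,
\begin{equation}\label{E:FAR}
\NN[\varrho_T,u_T]\le C\,(T-t)^{-1}y^{-1/b}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:ODE}, $\mathrm d\rho/\mathrm d(y^2)$ is a smooth function of $(y^2,\rho,\om)$, and $\om(y)=\eps\rho(y)^{-1}\int_0^1\rho(vy)v^2\dif v$. So if $\rho$ is $C^n$ in $y^2$, then $\om$ is $C^n$ and $\rho$ is $C^{n+1}$. At the origin $D-F=\frac{4\pi}3\rho(0)-\frac29>0$, hence $R/y^2$ has a positive limit. Then $w'=(3-w)(R-w)$ gives $w/R\to\frac35$.

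At infinity, $U,S,\rho^{1/2},D^{1/2}$ are $O(y^{-1/b})$. Thus $R=(F-D)/(\om^2-S^2)$ and $w$ both equal $\frac2b+O(y^{-1/b})$, and $\om'=O(y^{-1/b})$. This proves \eqref{E:FAR}.
\end{proof}

Differentiating $RG=D-F$ gives
\begin{equation}\label{E:RPRIME}
GR'=RG(2+\de R-w)-UQ,\qquad UQ:=wF+F'-2z\ka .
\end{equation}
In particular $Q(x_*)=0$. Expanding $Q$ in the variables $(\om,N)$, and $\T:=UQ/R$ in the variables $(\om,j)$, we find
\begin{align}
Q&=6\de+\de w-(2+5\de)N+UK(N),\qquad K(N)=2N(2-N)-\de(3-N)^2,\label{E:Q}\\
\T&=\de\om+\frac{\de b+2\om^2j}{1+j}-\om(3\om-\eps)\big(\de+(2+\de)j\big).\label{E:T}
\end{align}
For $x<x_*$, equations \eqref{E:BASIC}, \eqref{E:RN} and \eqref{E:RPRIME} yield
\begin{align}
j'&=(1+j)\Big(L-\frac\T G\Big), & L&:=2-bw-j(3-\ga w),\label{E:J}\\
N'&=R\Big(\eps+\ga N-\frac Qh\Big)-N(3-N),\label{E:N}\\
h'&=-R(h+\widetilde F), & \widetilde F&:=2\ka+\frac{UQ}z=\de+\frac{2\om(1+2j)+\de b/\om}{1+j}.\label{E:H}
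\end{align}

\subsection{Invariant regions}

\begin{lemma}\label{L:FORWARD}
For all $x<x_*$ we have $Q>0$ and $L>0$.
\end{lemma}

\begin{proof}
By \eqref{E:T} and Lemma~\ref{L:ENDS}, $\T>0$ near the origin, and $L\to0$ as $x\to-\infty$. Let $x_1\le x_*$ be the first zero of $\T$. If $\ga w\ge3$, then $L>0$ trivially. If $\ga w<3$, then \eqref{E:J} gives
\begin{equation}\label{E:LPRIME}
L'=(3-\ga w)(1+j)\Big(\frac\T G-L\Big)+\frac{5\de-1-\ga L}{3-\ga w}\,w' .
\end{equation}
As $5\de\ge1$, we have $L'>0$ at every $x<x_1$ where $L\le0$. One such point would force $\lim_{x\to-\infty}L<0$. Hence $L>0$ on $(-\infty,x_1)$, and it remains to show that $x_1=x_*$.

Suppose that $x_1<x_*$, and let $\om_1,w_1,j_1$ be the values at $x_1$. If $\ga w_1<3$, then \eqref{E:LPRIME} gives $L'\ge-CL$ just to the left of $x_1$. So $L(x_1)>0$ in either case. The affine function $w\mapsto L(w,j_1)$ equals $j_1(5\de-1)/b\ge0$ at $w=\frac2b$, and is therefore positive on $[w_1,\frac2b)$.

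Next, $\T$ is a concave quadratic in $\om$ that is positive at $\om=0$. Also $(1+j)\T$ is a concave quadratic in $j$ that equals $\de U(1+3\om)>0$ at $j=0$. It follows that $\T<0$ whenever $\om_1<\om<b$ and $j\ge j_1$. By \eqref{E:J}, $j'>0$ at any point of $[x_1,x_*)$ where $j=j_1$. Thus $j\ge j_1$ up to $x_*$, and $\T(x_*)<0$. This contradicts $Q(x_*)=0$.
\end{proof}

The inequality $L\ge0$ is equivalent to $\eps w\ge N(3-\ga w)$. At $N=1$ we would have $Q=\de(1+w)-2+U(2-4\de)<0$. Therefore, for $x\le x_*$,
\begin{equation}\label{E:ADM}
0<N<1,\qquad w_N:=\frac{3N}{\eps+\ga N}\le w\le\frac2b .
\end{equation}
We call any pair $(\om,N)$ satisfying \eqref{E:ADM} \emph{admissible}. To describe the second invariant region, put
\[
\theta=20\de-4\in[0,1],\qquad N_1=0.55+0.08\,\theta,\qquad \nu=N_1-N,\qquad h_0(\nu)=6\nu+7.5\,\nu^2 .
\]

\begin{lemma}\label{L:ALG1}
Let $(\om,N)$ be admissible. If $N\le N_1$, then $Q>0$. If $N<N_1$, then
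\begin{equation}\label{E:TRANS}
\eps+\ga N-\frac{N(3-N)}R<\frac Q{h_0(\nu)}+\frac{h_0(\nu)+\widetilde F}{6+15\nu}.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{A:ONE}.

\begin{lemma}\label{L:BACKWARD}
We have $N(x_*)>N_1$, and $h>h_0(\nu)$ at every $x<x_*$ where $N<N_1$.
\end{lemma}

\begin{proof}
The first claim follows from $Q(x_*)=0$ and Lemma~\ref{L:ALG1}. Suppose that $N<N_1$ and $h\le h_0(\nu)$ at some $x_0<x_*$. Let $x_1\in(x_0,x_*)$ be the next point where $N=N_1$. There $h>0=h_0$. So $h-h_0(\nu)$ has a last zero in $[x_0,x_1)$, and its derivative at that zero is nonnegative. This derivative equals $-R(h+\widetilde F)+(6+15\nu)N'$, which is negative by \eqref{E:N} and \eqref{E:TRANS}.
\end{proof}

\subsection{The reflection coefficient}

For $x<x_*$ define
\begin{equation}\label{E:QDEF}
M=\frac\om S,\quad p=2-N-gR,\quad B=\mu+(S+\om)p,\quad q=(1-M)B,\quad X=\int_{-\infty}^x\frac SG\dif x .
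\end{equation}
Near the origin $X$ is comparable to $y$. Since $G'(x_*)=-2\om\ka_*$, the coordinate $X$ ranges over $(0,\infty)$, and
\begin{equation}\label{E:HORIZON}
1-M\asymp x_*-x\asymp e^{-2\ka_*X}\quad\text{as }X\to\infty .
\end{equation}
Write $\Sigma=S+\om$ and $\zeta=(S-\om)/\Sigma$. From $M'=\ka/S$ we obtain
\begin{equation}\label{E:EDEF}
-q_X-2aq=(1-M^2)\,\E,\qquad \E:=\big(\ka-a(1+\zeta)\big)B-(S-\om)B' .
\end{equation}

\begin{lemma}
Let $\chi(R)=2-\frac32\de-g(1-g)R-\frac2R$. Then
\begin{equation}\label{E:EFORMULA}
\E=\E_1+h\big(g\eps+\om\chi(R)\big)+\zeta\big((\Sigma p)^2-2a\Sigma p-a\mu\big),
\end{equation}
where
\begin{equation}\label{E:EONE}
\begin{aligned}
\E_1={}&\big(1-\tfrac14\de^2\big)bN-1+\tfrac52\de-\tfrac{13}4\de^2
+\Big(\big(1-2\de+\tfrac94\de^2\big)N+\tfrac12\de-\tfrac{21}4\de^2\Big)\om\\
&+\big(1-\tfrac92\de+2\de N\big)\om^2+\frac{g\eps\de b}\om .
\end{aligned}
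\end{equation}
\end{lemma}

\begin{proof}
We have $\Sigma'=\ka-\Sigma(1+\frac\de2R)$. By \eqref{E:RPRIME} and \eqref{E:N},
\[
-Gp'=G\big[R(\eps+\ga N)-N(3-N)+gR(2+\de R-w)\big]-(\om+gU)Q .
\]
The square bracket plus $p(1+\frac\de2R)$ equals $p^2+R\big(g(3-w)+\chi(R)\big)$. Insert this into \eqref{E:EDEF}, and use $G=\zeta\Sigma^2$, $RG=h\om$ and $\om(3-w)=\eps$. The result is \eqref{E:EFORMULA} with
\[
\E_1=(\ka-a)(\mu+2\om p)-(\om+gU)Q .
\]
Substituting \eqref{E:Q} and $z=(3-N)\om+bN-\eps$ gives \eqref{E:EONE}.
\end{proof}

Since $S^2=\om^2(1+h/z)$, the right side of \eqref{E:EFORMULA} is an explicit function of $(\om,N,h)$.

\begin{lemma}\label{L:ALG2}
Let $(\om,N)$ be admissible and $h\ge0$. If $N<N_1$, assume also that $h\ge h_0(\nu)$. Then the right side of \eqref{E:EFORMULA} is positive. If $N\ge N_1$, then moreover $\ka>\frac12$.
\end{lemma}

The proof is in Appendix~\ref{A:TWO}. We can now state the main result of this section.

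\begin{proposition}\label{P:KEY}
We have $\ka_*>a$ and $B(x_*)>0$. For all $X\in(0,\infty)$,
\[
q>0,\qquad W:=-\frac{q_X}q>2a .
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{L:BACKWARD} and~\ref{L:ALG2}, $\E>0$ on $(-\infty,x_*]$ and $\ka_*>\frac12\ge a$. Since $\E(x_*)=(\ka_*-a)B(x_*)$, we get $B(x_*)>0$, so $q>0$ for large $X$. By \eqref{E:EDEF}, $e^{2aX}q$ has negative derivative. Both remaining claims follow.
\end{proof}

\section{Mode stability}\label{S:MODE}

In this section $T=0$ and $s=-\log(-t)$. Fix $Y>y_*$. A \emph{mode} with eigenvalue $\la\in\mathbb C$ is a nonzero radial solution of the linearisation of \eqref{E:EP} at \eqref{E:SS} of the form
\[
\big((-t)^2\dot\varrho,\ (-t)^\de\dot u\big)=e^{\la s}\psi(y),\qquad \psi\in C^4(\overline{B_Y}).
\]
The time derivative of \eqref{E:SS} is a mode $e^s\psi_1$ with $\la=1$.

\begin{theorem}[Mode stability]\label{T:MODE}
Every mode with $\re\la\ge0$ is a multiple of $e^s\psi_1$. There is no linearised solution of the form $e^s(\psi+s\psi_1)$ with $\psi\in C^4(\overline{B_Y})$ radial.
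\end{theorem}

\subsection{Reduction to a damped wave equation}

In the Lagrangian coordinates $(t,m)$, system \eqref{E:EP} reads
\[
r_{tt}+4\pi r^2\pa_m\varrho^\ga+\frac m{r^2}=0,\qquad \varrho=(4\pi r^2r_m)^{-1}.
\]
An Eulerian perturbation with mass perturbation $\dot m$ corresponds to the displacement $\xi=-\dot m/(4\pi r^2\varrho)$. It is recovered from $\xi$ by
\begin{equation}\label{E:RECOVER}
\dot\varrho=-r^{-2}\pa_r(r^2\varrho\,\xi),\qquad \dot u=(\pa_t+u\pa_r)\xi-\xi\,\pa_ru .
\end{equation}
In the coordinates $(t,m)$ the linearised equation is
\[
\xi_{tt}=4\pi r^2\pa_m\big(\varrho^2c^2\pa_m(4\pi r^2\xi)\big)+\Big(\frac{2m}{r^3}-8\pi r\,\pa_m\varrho^\ga\Big)\xi .
\]
This has the form $\xi_{tt}=\pa_m(\mathsf c^2\xi_m)+\mathcal V\xi$, with $\mathsf c=4\pi r^2\varrho c$ and some function $\mathcal V$. By time translation invariance, $u=r_t$ is a solution, and it does not vanish for $r>0$. Hence $f=\xi/u$ solves
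\begin{equation}\label{E:FEQ}
\pa_t(u^2f_t)=\pa_m(\mathsf c^2u^2f_m).
\end{equation}
For a mode, $\xi/r=-\varrho^{-1}\int_0^1\dot\varrho(t,vr)v^2\dif v$. Therefore $f=e^{(\la-1)s}\hat f(y)$ with $\hat f\in C^4([0,Y])$.

The characteristic fields of \eqref{E:FEQ} are
\[
\pa_\pm=\pa_t\pm\mathsf c\,\pa_m=e^s\big(\pa_s+(\om\pm S)\pa_x\big).
\]
For $y<y_*$ we use the coordinates $X$ from \eqref{E:QDEF} and $\tau=s+\int_{-\infty}^x\frac\om G\dif x$. They satisfy
\begin{equation}\label{E:NULL}
\pa_\tau\pm\pa_X=(1\mp M)\big(\pa_s+(\om\pm S)\pa_x\big),\qquad \tau-s-X=-\int_{-\infty}^x\frac{\mathrm dx}\Sigma=O(1).
\end{equation}
Let $I=\mathsf cu^2$. Equation \eqref{E:FEQ} says that the one-form with values $\pm I\pa_\pm f$ on $\pa_\pm$ is closed. This description is unchanged when the fields $\pa_\pm$ are rescaled, so
\begin{equation}\label{E:FEQ2}
\pa_\tau(If_\tau)=\pa_X(If_X).
\end{equation}
Up to a constant factor, $I=e^{2\mu s}y^4U^2\rho^{2g}$. Thus $I=e^{2\mu\tau}I_0(X)$, and by \eqref{E:QDEF} and \eqref{E:NULL},
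\[
\tfrac12(\pa_\tau+\pa_X)\log I=q,\qquad \pa_X\log I_0=2(q-\mu).
\]
Set $A=(\pa_\tau+\pa_X)f$. Then \eqref{E:FEQ2} becomes
\begin{equation}\label{E:FIRSTORDER}
(\pa_\tau-\pa_X+2\mu)A=2qf_X .
\end{equation}
Divide by $q>0$ and apply $\pa_\tau+\pa_X$. This gives $(\pa_\tau+\pa_X+W)(\pa_\tau-\pa_X+2\mu)A=2qA_X$, that is,
\[
(\pa_\tau+2\mu)(\pa_\tau+W)A=\varpi^{-1}\pa_X(\varpi A_X),\qquad \varpi=I_0/q .
\]
When $f$ or $A$ is $e^{(\la-1)\tau}$ times a function of $X$, we use the same letter for that function. The equations for these functions are
\begin{align}
(I_0f_X)_X&=(\la-1)(\la-1+2\mu)\,I_0f,\label{E:FODE}\\
(\varpi A_X)_X&=(\la-1+2\mu)(\la-1+W)\,\varpi A .\label{E:AODE}
\end{align}
By Lemma~\ref{L:ENDS}, Proposition~\ref{P:KEY}, \eqref{E:HORIZON} and \eqref{E:NULL},
\begin{equation}\label{E:WEIGHTS}
\begin{aligned}
&I_0\asymp X^4, && q\asymp X^{-1}, && W=O(X^{-1}) &&\text{as }X\to0,\\
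&I_0\asymp e^{-2\mu X},\quad && q\asymp e^{-2\ka_*X},\quad && W\to2\ka_* &&\text{as }X\to\infty .
\end{aligned}
\end{equation}

\subsection{The zero frequency}

Take $\la=0$. By Volterra iteration, \eqref{E:FODE} has a real solution $f_0$ with $f_0(0)=-1$ and $\pa_Xf_0=O(X)$. Any solution that is not a multiple of $f_0$ grows like $X^{-3}$ at the origin. Let $A_0=\pa_Xf_0-f_0$ be the corresponding solution of \eqref{E:AODE}. Then $A_0(0)=1$, and $\pa_XA_0$ is bounded near $0$ by \eqref{E:FIRSTORDER}.

\begin{lemma}\label{L:ZERO}
$A_0>0$ on $[0,\infty)$. The function $\hat f_0=e^{s-\tau}f_0$ has unbounded $y$-derivative as $y\uparrow y_*$.
\end{lemma}

\begin{proof}
\textit{Step 1: A cooperative system.} Let $\eta=U\hat f_0$. The displacement $\xi=r\eta=-u\,e^{-\tau}f_0$ defines a self-similar solution of the linearised equations. It therefore solves the linearised profile equations on $x<x_*$. By \eqref{E:RECOVER},
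\[
\dot D=-(3-w)D\eta,\qquad \dot\om=\om\eta'-\om'\eta .
\]
Denote the right side of \eqref{E:N} by $\mathcal F(\om,N,D)$, where $h=(D-F)/\om$. With $\om$ as the independent variable, the profile equations are
\[
\frac{\mathrm d\log D}{\mathrm d\om}=-\frac w{NU},\qquad \frac{\mathrm dN}{\mathrm d\om}=\frac{\mathcal F}{NU}.
\]
The variations of $\log D$ and $N$ at fixed $\om$ are
\begin{equation}\label{E:DONE}
d_1=\frac{\dot D}D+\frac{w\dot\om}{\om'}=\frac{\eta'}j-3\eta,\qquad d_2=\dot N-\frac{N'\dot\om}{\om'},
\end{equation}
and they satisfy
\begin{equation}\label{E:COOP}
d_1'=\frac wN\,d_2,\qquad d_2'=\Gamma d_2+\frac{RDQ}{\om h^2}\,d_1,\qquad \Gamma=\pa_N\mathcal F-\frac{N'}N .
\end{equation}
Both off-diagonal coefficients are positive, by Lemma~\ref{L:FORWARD}.

\textit{Step 2: $d_1$ is positive and increases to $+\infty$.} As $x\to-\infty$ we have $\eta\to-\frac23$ and $\eta'\to0$, so $d_1\to2$. In the same limit $w/N$ tends to a positive number, $\pa_N\mathcal F\to\eps U/\om-3=-1$, and $N'/N\to2$. Thus $\Gamma\to-3$.

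Suppose that $d_1>0$ on $(-\infty,x_0]$ and $d_2(x_0)\le0$. The function $d_2\exp(-\int\Gamma)$ is strictly increasing on that interval, so $d_2\to-\infty$ as $x\to-\infty$. This is impossible because $d_1$ has a finite limit. Hence $d_2>0$ as long as $d_1>0$, and both are positive for all $x<x_*$.

From \eqref{E:Q} we compute $-\pa_NQ=4\ka-2a$. From \eqref{E:H}, $h'(x_*)=-2R\ka_*$. Therefore
\[
\Gamma=-\frac{R\,\pa_NQ}h+O(1)=\frac{2-a/\ka_*}{x_*-x}+O(1)\quad\text{as }x\uparrow x_* .
\]
Since $a<\ka_*$, \eqref{E:COOP} gives $d_2\gtrsim(x_*-x)^{-1}$. Hence $d_1\uparrow\infty$.

\textit{Step 3: Conclusion.} By \eqref{E:DONE}, $\eta'=j(d_1+3\eta)$. Since $d_1$ increases to infinity, Gr\"onwall's inequality on short intervals ending at $x_*$ gives $\eta=o(d_1)$. Thus $\eta'\to+\infty$ and $\eta=o(\eta')$, which proves the second claim. By \eqref{E:NULL}, $A_0$ is a positive multiple of $\Sigma\eta'-(1-\Sigma N)\eta$. So $A_0>0$ for large $X$, as well as near $X=0$.

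Suppose that $A_0$ has zeros, and let $X_1\le X_2$ be the first and the last. At a zero, $\pa_Xf_0=f_0$, so \eqref{E:FIRSTORDER} gives $\pa_XA_0=-2qf_0$. As $f_0$ has the sign of $\eta$, we get $\eta(X_1)\ge0\ge\eta(X_2)$. But $\eta'=jd_1>0$ at every zero of $\eta$. This forces $X_1=X_2$ and $\eta(X_1)=0$. Then $\eta'(X_1)>0$ gives $A_0(X_1)>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:MODE}}

\begin{lemma}\label{L:VANISH}
Let $\re\la\ge0$ and $\la\ne0$. Let $A$ solve \eqref{E:AODE} on $(0,\infty)$, with
\begin{equation}\label{E:ABOUND}
|A|+|A_X|\le Ce^{(1-\re\la-2\ka_*)X}.
\end{equation}
Then $A\equiv0$.
\end{lemma}

\begin{proof}
The coefficient on the right of \eqref{E:AODE} exceeds its value at $\la=0$ by $\la(\la+W-2a)$. Hence $V=A/A_0$ solves
\[
(\varpi A_0^2V_X)_X=\la(\la+W-2a)\,\varpi A_0^2V .
\]
Multiply by $\overline V$ and integrate. The boundary term is $\varpi\big(A_X\overline A-|A|^2\pa_X\log A_0\big)$, which vanishes at $X=0$. On $[\frac12,\infty)$, $A_0$ is a positive solution of a linear equation with bounded coefficients, so $\pa_X\log A_0$ is bounded for $X\ge1$. By \eqref{E:WEIGHTS} and \eqref{E:ABOUND}, the boundary term and $\varpi|A|^2$ are then $O(e^{-2(\ka_*-a+\re\la)X})$. They decay because $\ka_*>a$.

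Multiplying the resulting identity by $\bar\la$ and taking real parts, we obtain
\[
\re\la\int_0^\infty\varpi A_0^2|V_X|^2\dif X+|\la|^2\int_0^\infty(\re\la+W-2a)\,\varpi|A|^2\dif X=0 .
\]
Since $W>2a$, it follows that $A\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MODE}]
Consider a mode with $\re\la\ge0$. By \eqref{E:NULL},
\[
A=e^{(1-\la)(\tau-s)}(1-M)\big((\la-1)\hat f+y\Sigma\hat f_y\big).
\]
Here $y\Sigma$ is smooth on $[0,y_*]$, so \eqref{E:HORIZON} gives \eqref{E:ABOUND}. If $\la\ne0$, then $A\equiv0$ by Lemma~\ref{L:VANISH}. Hence $f_X=0$ by \eqref{E:FIRSTORDER}, and $(\la-1)f=0$. If $\la=0$, then $f$ is a multiple of $f_0$, and it vanishes by Lemma~\ref{L:ZERO}. The time translation mode corresponds to $f=1$. After subtracting a multiple of it when $\la=1$, we have $\hat f=0$ on $[0,y_*]$ in all cases.

The equation for $\hat f$ has analytic coefficients near $y_*$, and its leading coefficient $G$ has a simple zero. So $y_*$ is a regular singular point. As $X\to\infty$, the characteristic exponents of \eqref{E:FODE} are $1-\la$ and $\la-1+2\mu$. By \eqref{E:HORIZON} and \eqref{E:NULL}, the Frobenius indices for $\hat f$ are therefore $0$ and $(a-\la)/\ka_*$. Both have real part less than $1$, whereas $\hat f=O(|y-y_*|^2)$. Hence $\hat f=0$ on $[y_*,Y]$ too, and \eqref{E:RECOVER} gives the first claim.

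A solution $e^s(\psi+s\psi_1)$ would correspond to $f=s+\hat f(y)$. Then $A=(1-M)(1+y\Sigma\hat f_y)$ is independent of $\tau$. It solves \eqref{E:AODE} with $\la=1$ and satisfies \eqref{E:ABOUND}. Since $A(0)=1$, this contradicts Lemma~\ref{L:VANISH}.
\end{proof}

\section{Nonlinear stability of the core}\label{S:NONLINEAR}

Fix $Y>y_*$. Given $T$, put $s=\log\frac T{T-t}$ and
\[
\Phi(s,\by)=(\Phi_0,\Phi_1)=(T-t)^\de\Big(\frac{2c}\de,\,u\Big)\big(t,(T-t)^b\by\big),\qquad \by\in B_Y .
\]
Then \eqref{E:EP} becomes the autonomous symmetric hyperbolic system
\begin{equation}\label{E:PHI}
\pa_s\Phi+\de\Phi+(b\by+\Phi_1)\cdot\nabla\Phi+\frac\de2\Phi_0\,(\dv\Phi_1,\nabla\Phi_0)+\big(0,\mathcal G[\varrho(\Phi_0)]\big)=0,
\end{equation}
where
\[
\varrho(\Phi_0)=\Big(\frac{\de^2\Phi_0^2}{4\ga}\Big)^{1/\de},\qquad \mathcal G[\varrho](\by)=4\pi\by\int_0^1\varrho(v\by)v^2\dif v .
\]
All spaces $H^n$ in this section consist of radial pairs on $B_Y$. The operator $\mathcal G$ is bounded in every Sobolev norm on $B_Y$.

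By Lemma~\ref{L:ENDS}, the profile is a smooth steady state $\bar\Phi$ of \eqref{E:PHI}, with sound speed $\bar c=yS>0$. For $\Psi=\Phi-\bar\Phi$ we write \eqref{E:PHI} as
\[
\pa_s\Psi=\bL\Psi+\mathbf N(\Psi).
\]
The linear operator $\bL$ is the sum of $-\mathbf A$, a multiplication operator and the linearised gravity term, where
\[
\mathbf A\Psi=\om\,\by\cdot\nabla\Psi+\bar c\,(\dv\Psi_1,\nabla\Psi_0).
\]
The remainder $\mathbf N$ is at least quadratic.

On $\pa B_Y$ the normal characteristic speeds are $Y\om$ and $Y\om\pm\bar c$. They are positive because $Y>y_*$, and they remain so for small $\Psi$. No boundary condition is therefore needed. Indeed, one extends the data and coefficients to $\R^3$, cuts off $\mathcal G$ outside $B_Y$, and applies the theory of symmetric hyperbolic systems \cite{Kato75}. The $L^2$ energy inequality on $B_Y$ shows that the restriction to $B_Y$ does not depend on the extension. In this way $\bL$ generates a $C_0$-semigroup on each $H^n$. Likewise, small smooth data give a smooth solution of \eqref{E:PHI}, which depends continuously on the data and continues as long as $\|\Psi\|_{H^4}$ stays small.

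\subsection{Decay of the linearised flow}

Let $\Lambda_n=\bar c^{\,2n}\Delta^n$. On radial pairs, $\|\Lambda_n\Psi\|_{L^2}+\|\Psi\|_{L^2}$ is equivalent to $\|\Psi\|_{H^{2n}}$. This follows from interior elliptic regularity and interpolation, because $\Delta^n$ equals $\pa_y^{2n}$ plus lower order terms away from the origin.

\begin{lemma}\label{L:ENERGY}
For all sufficiently large $n$, smooth solutions of \eqref{E:PHI} with $\|\Psi\|_{H^{2n}}$ small satisfy
\begin{equation}\label{E:ENERGY}
\frac{\mathrm d}{\mathrm ds}\|\Lambda_n\Psi\|_{L^2}^2\le-4\|\Lambda_n\Psi\|_{L^2}^2+C_n\|\Psi\|_{L^2}^2+C_n\|\Psi\|_{H^{2n}}^3 .
\end{equation}
Solutions of $\pa_s\Psi=\bL\Psi$ satisfy the same bound without the cubic term.
\end{lemma}

\begin{proof}
We write $\simeq$ for equality up to terms bounded in $L^2$ by $C_n\|\Psi\|_{H^{2n-1}}$. Let $\mathbf e=\by/y$ and $\mathsf J\Psi=(\mathbf e\cdot\Psi_1,\mathbf e\Psi_0)$. Since $\Psi$ is radial and $\om_y/y$, $\bar c_y/y$ are bounded, the Leibniz rule gives
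\[
\Delta^n\mathbf A\Psi\simeq\mathbf A\Delta^n\Psi+2n\big((y\om)_y+\bar c_y\mathsf J\big)\Delta^n\Psi .
\]
Moreover, as operators,
\[
\bar c^{\,2n}\mathbf A=\mathbf A\,\bar c^{\,2n}-2n\frac{\bar c_y}{\bar c}\big(y\om+\bar c\,\mathsf J\big)\bar c^{\,2n}.
\]
The terms containing $\mathsf J$ cancel, and $(y\om)_y-y\om\bar c_y/\bar c=\ka$. Gravity is of lower order, since $\Delta^n\mathcal G[\varrho]=4\pi\nabla\Delta^{n-1}\varrho$. Hence
\[
\Lambda_n\bL\Psi\simeq-\mathbf A\Lambda_n\Psi-2n\ka\,\Lambda_n\Psi+\mathsf M\Lambda_n\Psi,
\]
where $\mathsf M(\by)$ is a bounded matrix independent of $n$.

Pair this with $\Lambda_n\Psi$ and integrate the first term by parts. The boundary term has a good sign, and the interior term is at most $C\|\Lambda_n\Psi\|_{L^2}^2$ with $C$ independent of $n$. As $\ka\ge\frac\eps3$, the linear estimate follows for large $n$ by interpolating the $H^{2n-1}$ norm.

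In the nonlinear equation, the first order part of $\mathbf N$ is symmetric with coefficients linear in $\Psi$. We integrate it by parts together with $\mathbf A$, and the boundary term keeps its sign. The commutators and the nonlinear part of gravity are $O(\|\Psi\|_{H^{2n}}^2)$ in $L^2$ by the Moser estimates.
\end{proof}

Fix $n\ge3$ such that \eqref{E:ENERGY} holds for both $n$ and $n+1$, and put $k=2n+2$. In the present variables, the time translation mode is $e^s\Psi^*$ with $\Psi^*=\de\bar\Phi+b\by\cdot\nabla\bar\Phi$.

\begin{proposition}\label{P:SEMIGROUP}
There are $\sigma\in(0,1)$ and a bounded real linear functional $\ell$ on $H^{2n}$ such that $\ell(\Psi^*)=1$, $\ell(e^{s\bL}\Psi)=e^s\ell(\Psi)$, and
\[
\big\|e^{s\bL}\big(\Psi-\ell(\Psi)\Psi^*\big)\big\|_{H^{2n}}\le Ce^{-\sigma s}\|\Psi\|_{H^{2n}}\qquad(s\ge0).
\]
\end{proposition}

\begin{proof}
Lemma~\ref{L:ENERGY} and the $L^2$ bound for the semigroup give
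\[
\|e^{s\bL}\Psi\|_{H^{2n}}\le Ce^{-2s}\|\Psi\|_{H^{2n}}+C(s)\|\Psi\|_{L^2}.
\]
Since $H^{2n}$ embeds compactly in $L^2$, there are finite rank orthogonal projections $\Pi$ of $H^{2n}$ with $\|1-\Pi\|_{H^{2n}\to L^2}$ arbitrarily small. So the essential norm of $e^{s\bL}$ is at most $Ce^{-2s}$.

By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN00}, the spectrum of $\bL$ in $\{\re\la\ge-1\}$ then consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, the semigroup decays exponentially on the spectral complement of the eigenvalues with $\re\la\ge0$. As $H^{2n}\subset C^4$, Theorem~\ref{T:MODE} shows that $1$ is the only such eigenvalue and that it is algebraically simple. Its spectral projection defines $\ell$.
\end{proof}

\subsection{Selection of the collapse time}

\begin{proposition}\label{P:CORE}
Assume \eqref{E:CLOSE} with $\alpha_0$ small. There is $T=1+O(\alpha)$ for which the solution of \eqref{E:PHI} exists for all $s\ge0$ and satisfies $\|\Psi(s)\|_{H^k}\le C\alpha e^{-\sigma s}$.
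\end{proposition}

\begin{proof}
For $T$ near $1$, the initial datum satisfies
\[
\Psi(0)=T^\de\bar\Phi(T^b\,\cdot)-\bar\Phi+O(\alpha)=(T-1)\Psi^*+O(\alpha+|T-1|^2)\quad\text{in }H^k .
\]
We may thus fix $C_1$ so that $\pm\ell(\Psi(0))>\alpha$ at $T=1\pm C_1\alpha$. Let $|T-1|\le C_1\alpha$.

Suppose that on some interval $[0,s_1]$
\begin{equation}\label{E:BOOT}
|\ell(\Psi(s))|\le\alpha e^{-\sigma s},\qquad \|\Psi(s)\|_{H^k}\le\alpha^{2/3}e^{-\sigma s}.
\end{equation}
We have $\|\mathbf N(\Psi)\|_{H^{2n}}\le C\|\Psi\|_{H^k}^2$. Duhamel's formula and Proposition~\ref{P:SEMIGROUP} then give $\|\Psi\|_{H^{2n}}\le C\alpha e^{-\sigma s}$. Inserting this into \eqref{E:ENERGY} at level $n+1$ yields
\begin{equation}\label{E:IMPROVED}
\|\Psi(s)\|_{H^k}\le C\alpha e^{-\sigma s},
\end{equation}
which improves the second bound in \eqref{E:BOOT}. So the solution exists and obeys \eqref{E:IMPROVED} as long as the first bound holds. During that time,
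\[
\frac{\mathrm d}{\mathrm ds}\ell(\Psi)=\ell(\Psi)+O(\alpha^2e^{-2\sigma s}).
\]
Hence $e^{\sigma s}|\ell(\Psi)|$ has positive derivative whenever it reaches $\alpha$.

Consider the set of $T$ for which $e^{\sigma s}\ell(\Psi)$ first leaves $[-\alpha,\alpha]$ upwards, possibly at $s=0$, and the set for which it first leaves downwards. By the last observation and continuous dependence, both are relatively open in $[1-C_1\alpha,1+C_1\alpha]$. They are disjoint, and each contains an endpoint. Some $T$ therefore belongs to neither, and for it \eqref{E:IMPROVED} holds for all $s\ge0$.
\end{proof}

\section{Proof of the main theorem}\label{S:PROOF}

Part (i) of Theorem~\ref{T:MAIN} is Proposition~\ref{P:CORE} written in the original variables. For part (ii) we need only a short time result away from the origin.

\begin{lemma}\label{L:EXTERIOR}
There are $n_0,C>0$, depending only on $\ga$, with the following property. Let $r_0,\vartheta>0$. Let $(u,c,m)$ be smooth data on $[\frac12r_0,2r_0]$ at time $t_0$, with $c,m>0$, $\pa_rm=4\pi r^2\varrho$ and $\NN\le n_0/\vartheta$. Then there is a smooth solution with $c>0$ on a domain of determinacy that contains $[t_0,t_0+2\vartheta]\times[\frac34r_0,\frac54r_0]$. For two such solutions, the supremum over this rectangle of
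\[
\frac\vartheta{r_0}\big(|u-\tilde u|+|c-\tilde c|\big)+\frac{\vartheta^2}{r_0^3}|m-\tilde m|
\]
is at most $C$ times its supremum over the initial interval.
\end{lemma}

\begin{proof}
The unknowns solve the diagonal hyperbolic system
\[
\big(\pa_t+(u\pm c)\pa_r\big)\Big(u\pm\frac{2c}\de\Big)=\mp\frac{2cu}r-\frac m{r^2},\qquad (\pa_t+u\pa_r)m=0,
\]
which propagates $c>0$ and $\pa_rm=4\pi r^2\varrho$. It is invariant under independent changes of the units of length and time. In the units $r_0$ and $\vartheta/n_0$, the data have bounded $C^1$ norm on $[\frac12,2]$, and the required time of existence is $2n_0$. For small $n_0$, the classical $C^1$ theory gives existence, persistence of smoothness, and the difference estimate along characteristics.
\end{proof}

By \eqref{E:FAR}, we can choose $Y_0$ so that $(T-t)\NN[\varrho_T,u_T]\le\frac12n_0$ for $y\ge\frac15Y_0$. Let $Y\ge Y_0$, and decrease $\alpha_0$ if necessary. We apply Lemma~\ref{L:EXTERIOR} for every $r_0>0$.
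\begin{itemize}
\item If $r_0\ge\frac12YT^b$, take $t_0=0$ and $\vartheta=1$. The hypothesis on $\NN$ follows from \eqref{E:CLOSE} and \eqref{E:ENVELOPE}.
\item If $r_0<\frac12YT^b$, define $t_0$ by $r_0=\frac12Y(T-t_0)^b$ and take $\vartheta=T-t_0$. The initial interval lies in $\mathcal C$, and the hypothesis follows from \eqref{E:DECAY}.
\end{itemize}
By uniqueness in domains of determinacy, these solutions agree with the solution in $\mathcal C$ and with each other. Together with $\mathcal C$ they cover $([0,T]\times\R^3)\setminus\{(T,0)\}$.

In the second case we also compare with \eqref{E:SS}. By \eqref{E:DECAY} and the difference estimate, the velocities and sound speeds differ at $(T,r_0)$ by
\[
O(r_0\vartheta^{\sigma-1})=O\big(r_0^{(\sigma-\de)/b}\big).
\]
By Definition~\ref{D:YAHIL}(iii), $\varrho_T\to k_2r^{-2/b}$ and $u_T\to-k_1r^{-\de/b}$ as $t\uparrow T$. This gives \eqref{E:FINAL} and completes the proof of Theorem~\ref{T:MAIN}. \qed

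\medskip
To obtain data of finite mass and energy, fix a smooth function $0<\phi\le1$ with $\phi=1$ on $[0,2]$ and $\phi(r)=1/r$ for large $r$. Keep the velocity $u_1(0,\cdot)$ and multiply the sound speed of $\varrho_1(0,\cdot)$ by $\phi(r/Y)$. The left side of \eqref{E:CLOSE} vanishes, and the density is $O(r^{-10})$. By \eqref{E:FAR}, $\NN\le CY^{-1/b}\le\frac12n_0$ for $r\ge2Y$ once $Y$ is large.

\appendix

\section{The algebraic inequalities}\label{A:ALG}

Recall that $\de=0.2+0.05\theta$, $\eps=0.4-0.15\theta$ and $a=0.5-0.125\theta$. Let
\[
\beta=\frac{5\de-1}\eps\in[0,\theta],\qquad \iota=\frac\de\eps=\frac{1+\beta}2 .
\]
At fixed $N$, \eqref{E:RN} shows that $R$ is affine in $w$ and that $j$ is decreasing in $w$, while $z$ is increasing. Evaluating at the ends of the interval in \eqref{E:ADM}, we find for every admissible pair that
\begin{gather}
R\text{ lies between }\frac2b\text{ and }R_N=\frac{N(5+\beta N)}{\eps+\ga N},\label{E:RRANGE}\\
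j\le\frac{2+\beta N}3,\qquad \frac1z\le\frac{0.6}N+\frac{1.5+0.9\beta}{5+\beta N}\le\frac{0.6}N+0.3+0.18\theta .\label{E:JZ}
\end{gather}

\subsection{Proof of Lemma~\ref{L:ALG1}}\label{A:ONE}

Here $0\le\nu\le0.63$.

\textit{Step 1: We show that}
\begin{equation}\label{E:QLOWER}
Q\ge\min\big\{0.05+3\nu,\ N(0.118+2.75\nu)\big\}.
\end{equation}
By \eqref{E:Q}, $Q$ is concave in $\om$, so it suffices to consider $w=\frac2b$ and $w=w_N$. At $w=\frac2b$ we have $U=0$. Since $2\de/b\ge0.5+0.156\theta$,
\[
Q=6\de+\frac{2\de}b-(2+5\de)N\ge0.05+0.078\theta-0.02\theta^2+3\nu\ge0.05+3\nu .
\]
At $w=w_N$ we have $U=\frac23-\frac N{3(1+\iota N)}$, and $Q=N\Theta(N)$ with
\[
\Theta(N)=\frac{3\de}{\eps+\ga N}+\Big(\frac23-\de-\frac23(2+\de)N\Big)-\frac{K(N)}{3(1+\iota N)}.
\]
Each of the three terms is convex in $N\ge0$. For the last one this follows from polynomial division and $K(-1/\iota)<0$. At $N=N_1$,
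\begin{gather*}
1.0375\le\eps+\ga N_1\le1.06-0.0225\theta,\qquad 3.825+0.635\theta\le3(1+\iota N_1)\le3.825+1.065\theta,\\
0<K\le0.3945-0.0722\theta,\qquad \pa_NK\ge2.78-0.115\theta,\qquad \frac{\iota K}{1+\iota N_1}\le0.255 .
\end{gather*}
Estimating the three terms separately gives
\begin{align*}
\Theta(N_1)&\ge(0.566+0.153\theta)-(0.34+0.1884\theta)-(0.1032-0.0308\theta)\ge0.118,\\
-\pa_N\Theta(N_1)&\ge(0.64+0.186\theta)+(1.466+0.033\theta)+(0.66-0.214\theta)\ge2.75 .
\end{align*}
Convexity now yields \eqref{E:QLOWER}. In particular $Q>0$.

\textit{Step 2: Reduction of \eqref{E:TRANS}.} By \eqref{E:JZ}, $j\le0.877$, so $(1+j)^2\le1.28(1+2j)$. Since $\de b\ge0.16$,
\[
\widetilde F\ge\de+\frac{2\sqrt{2\de b(1+2j)}}{1+j}\ge\frac65,\qquad \frac{h_0+\widetilde F}{6+15\nu}\ge\frac15+\frac\nu2 .
\]
By \eqref{E:RRANGE}, the left side of \eqref{E:TRANS} is at most the larger of its values at $R=\frac2b$ and $R=R_N$. Using $N=0.55-\nu+0.08\theta\le0.63$, we bound these values by
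\begin{align*}
\eps+\frac{\theta N}8+\frac{bN^2}2&\le\mathfrak a_1:=0.4+0.4(0.55-\nu)^2,\\
(\eps+\ga N)\Big(1-\frac{3-N}{5+\beta N}\Big)&\le(\eps+\ga N)\Big(\frac{2+N}5+\frac{\beta N(3-N)}{25}\Big)\\
&\le\mathfrak a_2:=(1.06-1.2\nu)(0.51-0.2\nu+0.076\theta).
\end{align*}
It remains to show that $P_i=h_0(\nu)\big(\mathfrak a_i-\frac15-\frac\nu2\big)$ is smaller than the right side of \eqref{E:QLOWER}, for $i=1,2$.

\textit{Step 3: Three quartics.} Both $P_2$ and $N$ are affine in $\theta$, and $N\ge0.55-\nu$. We therefore need only consider
\begin{align*}
P_1&=1.926\nu-3.2325\nu^2-4.65\nu^3+3\nu^4,\\
P_2|_{\theta=0}&=2.0436\nu-5.3895\nu^2-8.49\nu^3+1.8\nu^4,\\
P_2|_{\theta=1}&=2.52696\nu-5.3325\nu^2-9.174\nu^3+1.8\nu^4 .
\end{align*}
All three are at most $3\nu$. Subtract them from $N(0.118+2.75\nu)$, with $N=0.55-\nu$ for the first two and $N=0.63-\nu$ for the third. The differences are
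\begin{align*}
&0.0649-0.5315\nu+0.4825\nu^2+(4.65\nu^3-3\nu^4),\\
&0.0649-0.6491\nu+2.6395\nu^2+(8.49\nu^3-1.8\nu^4),\\
&0.07434-0.91246\nu+2.5825\nu^2+(9.174\nu^3-1.8\nu^4).
\end{align*}
On $[0,0.63]$ the first bracket is convex, so it is at least $0.462\nu-0.06$, its tangent at $0.2$. The second bracket is nonnegative. The third is at least $8\nu^3\ge0.24\nu-0.016$. With these replacements, each line becomes a quadratic with positive leading coefficient and negative discriminant. This proves \eqref{E:TRANS}. \qed

\subsection{Proof of Lemma~\ref{L:ALG2}}\label{A:TWO}

We distinguish three cases and attach the following quantities to them.
\[
\begin{array}{c|c|c|c|c}
\text{Case}&N&\underline\chi&\mathfrak b&\bar\zeta\\ \hline
\text{I}&0<N\le\frac14&0.26-0.08\theta&a+a^2&1-1.8N\\
\text{II}&\frac14<N<N_1&0.138+0.037\theta&a&0.02+1.7\nu\\
\text{III}&N_1\le N<1&0&a&\text{not needed}
\end{array}
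\]
Then $\nu\in[0.3,0.63]$ in Case I and $\nu\in[0,0.38]$ in Case II.

\textit{Step 1: In all cases,}
\begin{equation}\label{E:ELOWER}
\E\ge\E_1+h(g\eps+\om\underline\chi)-\mathfrak b\,\zeta .
\end{equation}
In Cases II and III we use $(\Sigma p)^2-2a\Sigma p-a\mu\ge-a$ in \eqref{E:EFORMULA}. We must then show that $\chi(R)\ge\underline\chi$. We have
\[
\chi(R)\ge1.7-0.075\theta-0.2475R-\frac2R,
\]
and the right side is concave in $R$. By \eqref{E:RRANGE}, $R\in[2.5,4]$ in Case III. In Case II, $R\in[\hat R,3.42]$, where
\[
\hat R=\frac5{4\eps+\ga}=\frac5{2.8-0.55\theta},\qquad 0.2475\hat R\le0.442+0.108\theta .
\]
The bound $\chi\ge\underline\chi$ holds at the endpoints of these intervals, hence throughout.

In Case I we use $(\Sigma p)^2-2a\Sigma p-a\mu\ge\frac12(\Sigma p)^2-a-a^2$ and $\zeta\Sigma^2=h\om/R$. We must then bound
\begin{align*}
\chi(R)+\frac{p^2}{2R}&=1-2\de+gN-g\Big(1-\frac{3g}2\Big)R-\frac{N(4-N)}{2R}\\
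&\ge0.6-0.1\theta+0.55N-0.09625R-\frac{2N}R .
\end{align*}
The last expression is concave in $R$. By \eqref{E:RRANGE}, $R$ lies between $\frac{5N}{\eps+\ga N}\le\hat R$ and $\frac2b$. At these endpoints the expression is at least $0.268-0.083\theta$ and $0.28-0.1\theta$ respectively. Both are at least $\underline\chi$.

\textit{Step 2: Elimination of $h$.} We have $\zeta=Z(h/z)$, where $Z(v)=v/(1+\sqrt{1+v})^2$. The quotient $Z(v)/v$ is decreasing, $Z(v)\le v/(4+v)$, and the inverse of $Z$ is $\zeta\mapsto4\zeta/(1-\zeta)^2$. Since $g\eps\ge0.22-0.08\theta$,
\begin{equation}\label{E:GEPS}
2.76\,g\eps\ge a,\qquad 3.7\,g\eps\ge a+a^2 .
\end{equation}

In Case III, \eqref{E:JZ} gives $z\ge0.69$. Hence $\ka\ge bN+\frac12\de z\ge0.44+0.069>\frac12$. Also $a\zeta\le ah/(4z)\le g\eps h$, so $\E\ge\E_1$. As $\E_1$ is increasing in $N$, it suffices in this case to prove $\E_1>0$ at $N=N_1$. This is included in Step 3.

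In Cases I and II we claim that
\begin{equation}\label{E:CLAIM}
g\eps(4z+h_0)\ge\mathfrak b,\qquad Z(h_0/z)\le\bar\zeta .
\end{equation}
In Case I, \eqref{E:JZ} gives $1/z\le0.72/N$. Thus $4z+h_0\ge5.55N+6\nu+0.675\ge3.7$. Moreover $Nh_0\le N(0.63-N)(10.725-7.5N)$, which increases on $[0,\frac14]$ to less than $0.85$. Therefore
\[
\frac{h_0}z\le\frac{0.612}{N^2}\le\frac{4\bar\zeta}{(1-\bar\zeta)^2}.
\]
In Case II, \eqref{E:JZ} and $N(0.55-\nu)\le0.3465$ give
\[
\frac1z\le\frac{0.6}{0.55-\nu}+0.35 .
\]
The resulting lower bound for $z$ is concave in $\nu$, so $z\ge0.69-1.15\nu$ and $4z+h_0\ge2.76$. Furthermore,
\[
(0.55-\nu)\Big(4\bar\zeta-(1-\bar\zeta)^2\frac{h_0}z\Big)\ge0.044-0.907\nu+\nu^2(5.35+1.58\nu-19.9\nu^2).
\]
For $\nu\le0.2$ the last bracket is at least $4.87$, and the resulting quadratic has negative discriminant. For $0.2\le\nu\le0.38$, the product of $\nu$ and that bracket is concave and exceeds $0.97$ at both ends. So the right side is positive. Together with \eqref{E:GEPS}, this proves \eqref{E:CLAIM}.

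By \eqref{E:CLAIM}, the function $g\eps+\om\underline\chi-\mathfrak bZ(h/z)/h$ is nonnegative at $h=h_0$, and it increases with $h$. Hence \eqref{E:ELOWER} gives, for $h\ge h_0$,
\[
\E\ge\J:=\E_1+h_0(\nu)(g\eps+\om\underline\chi)-\mathfrak b\,\bar\zeta .
\]

\textit{Step 3: $\J>0$.} We regard $\J$ as a function of $\theta\in[0,1]$, of $\om\in(0,0.8]$, and of $\nu$ in the closed interval of the relevant case, with $N=N_1-\nu$. Admissibility is no longer needed. The value $\nu=0$ in Case II gives the inequality required in Case III.

At fixed $(\nu,\om)$, the function $\J$ is concave in $\de$. Indeed, $\mathrm dN/\mathrm d\de=1.6$ and $|N|\le0.63$. In \eqref{E:EONE}, the coefficient of $\om^0$ has second derivative less than $-9$, and that of $\om^2$ has second derivative $6.4$. The coefficients of $\om$ and $\om^{-1}$ are concave, and so is $g\eps$. Finally, $\mathfrak b\bar\zeta$ is affine in Case II, and in Case I it is a product of positive, decreasing, convex functions. It is thus enough to take $\theta=0$ and $\theta=1$. For these values,
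\[
\J\ge\J_0+\J_1\om+\J_2\om^2+\frac{\J_3}\om ,
\]
where $(\J_2,\J_3)=(0.32-0.4\nu,\ 0.0352)$ for $\theta=0$, $(\J_2,\J_3)=(0.19-0.5\nu,\ 0.02636)$ for $\theta=1$, and
\[
\begin{array}{c|c|l|l}
\text{Case}&\theta&\J_0&\J_1\\ \hline
\text{I}&0&-0.2019-0.822\nu+1.65\nu^2&0.2695+0.87\nu+1.95\nu^2\\
\text{I}&1&-0.044-0.8227\nu+1.054\nu^2&0.2004+0.439\nu+1.35\nu^2\\
\text{II}&0&-0.2044-0.322\nu+1.65\nu^2&0.2695+0.138\nu+1.035\nu^2\\
\text{II}&1&-0.1206-0.5321\nu+1.054\nu^2&0.2004+0.409\nu+1.312\nu^2
\end{array}
\]
In each row we apply $v\om+\J_3/\om\ge2\sqrt{v\J_3}$ with a suitable $v>0$.

In Case I with $\theta=0$, we have $\J_0\ge-0.3$ and $\J_1+\J_2\om\ge0.706$, so $\J\ge-0.3+0.315>0$. With $\theta=1$, we have $\J_0\ge-0.205$ and $\J_1+\J_2\om\ge0.45$, so $\J\ge-0.205+0.217>0$.

In Case II we have $\J_2\ge0$. The inequality $\om^2\ge0.56\om-0.0784$ gives
\[
\J\ge\J_0-0.0784\J_2+2\sqrt{v\J_3},\qquad v=\J_1+0.56\J_2 .
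\]
For $\theta=0$, $v=0.4487-0.086\nu+1.035\nu^2\ge0.4469$, and so
\[
\J\ge0.0213-0.2907\nu+1.65\nu^2>0 .
\]
For $\theta=1$, $v=0.3068+0.129\nu+1.312\nu^2$ lies in $[0.3068,0.546]$. On this interval $2\sqrt{v\J_3}\ge0.1798+\frac14(v-0.3068)$ by concavity, and so
\[
\J\ge0.0443-0.4607\nu+1.382\nu^2>0 .
\]
This completes the proof. \qed

\end{document}
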